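\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[margin=3.2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\mt}{\widetilde M}
\newcommand{\ft}{\widetilde f}

\title[Ergodicity in dimension four]{Ergodicity of partially hyperbolic diffeomorphisms in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a conservative $C^2$ partially hyperbolic diffeomorphism with one-dimensional center on a closed 4-manifold is ergodic, unless some 3-torus is tangent to $E^s\oplus E^u$. This is the four-dimensional version of the ergodicity conjecture of Hertz-Hertz-Ures. The result holds in every dimension if one of the strong bundles is one-dimensional. It is deduced from a description of the non-wandering diffeomorphisms which are not accessible.
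\end{abstract}

\maketitle

\section{Introduction}

For conservative partially hyperbolic diffeomorphisms with one-dimensional center, ergodicity is the rule: it follows from accessibility, which holds on an open and dense set \cite{BW,HHU1}. It remains to find the exceptions. Hertz, Hertz and Ures conjectured that in dimension 3 every non-ergodic example has a torus tangent to $E^s\oplus E^u$ (see \cite{HHU2,CHHU}). The same statement makes sense in any dimension, as long as the center is one-dimensional. In this paper we prove it in dimension 4.

An \emph{$su$-torus} is a $C^1$-immersed hypersurface, homeomorphic to a torus, which is tangent to $E^s\oplus E^u$.

\begin{teoA}
Let $f$ be a volume preserving $C^2$ partially hyperbolic diffeomorphism of a closed connected manifold $M$, with $\dim E^c=1$. Suppose that $\dim M=4$, or more generally that $E^s$ or $E^u$ is one-dimensional. If there is no $su$-torus, then $f$ is a $K$-system, and hence is ergodic and mixing.
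\end{teoA}

Nothing is assumed about the topology of $M$, the isotopy class of $f$, or dynamical coherence. The main step is a topological statement which needs neither a volume nor second derivatives.

\begin{teoB}
Let $f$ be a $C^1$ partially hyperbolic diffeomorphism of a closed connected manifold $M$, with $\dim E^c=1$ and with $E^s$ or $E^u$ one-dimensional. Suppose that every point is non-wandering. Then one of the following holds:
\begin{enumerate}
\item $f$ is accessible;
\item there is an $su$-torus;
\item $E^s\oplus E^u$ is tangent to a minimal foliation, which has a transverse invariant measure, and $f$ multiplies this measure by a constant $\lambda\neq1$.
\end{enumerate}
\end{teoB}

Each option occurs, the third one for linear Anosov maps of tori. In that option $\lambda$ is an eigenvalue of the action on the first cohomology, once $E^c$ is oriented. So for $f$ homotopic to the identity, $su$-tori are the only obstruction to accessibility.

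In dimension 3 the conjecture was first proved for particular manifolds: nilmanifolds \cite{HHU2}, Anosov classes on the torus \cite{HU,GS}, and hyperbolic manifolds \cite{FP1}, among others. Fenley and Potrie obtain the general case from their classification of chain-transitive systems \cite{FP3}, together with \cite{FP2}. Feng and Ures \cite{FU} have since proved accessibility of collapsed Anosov flows without recurrence when the fundamental group is not virtually solvable. In higher dimensions, the results we know of start from a model. Hammerlindl \cite{H2} treats systems leaf conjugate to skew products or suspensions over nilmanifold automorphisms, and Gogolev and Shi \cite{GoS} treat certain maps of tori. No list of models is available in dimension 4, where even codimension one Anosov flows turn out not to be all suspensions \cite{FMP}.

We follow the scheme of Fenley and Potrie in \cite{FP1}, which builds on \cite{HHU2}. Lack of accessibility produces an invariant lamination. One shows that it has a unique minimal set, collapses the complementary regions, and confronts the geometry of the resulting minimal foliation with the hyperbolicity of $f$ along its leaves. A transverse invariant measure makes this foliation very rigid \cite[Section 5]{FP1}, so the real issue is to exclude foliations without such a measure. In \cite{FP1} this is done with Novikov's theorem, pseudo-Anosov flows and classification results, all of which are three-dimensional. We replace them by a version of the Franks-Newhouse theorem for the leaves (Proposition \ref{p.gps}). In particular, in dimension 3 our argument does not use any classification. It does use that one strong bundle is a line field, and we make no claim when both have dimension at least two.

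\section{Setting and strategy}

\subsection{Definitions}
A $C^1$ diffeomorphism $f$ is \emph{partially hyperbolic} if it preserves a continuous splitting $TM=E^s\oplus E^c\oplus E^u$ into non-trivial bundles such that, for some metric and all unit vectors $v^\sigma\in E^\sigma(x)$,
$$\|Dfv^s\|<\min\{1,\|Dfv^c\|\},\qquad \|Dfv^u\|>\max\{1,\|Dfv^c\|\}.$$
Replacing $f$ by $f^{-1}$ if necessary, we assume that $\dim E^c=\dim E^u=1$. We fix $\theta<1<K$ with $\|Df|_{E^s}\|,\|Df^{-1}|_{E^u}\|\le\theta$ and $\|Df^{\pm1}\|\le K$.

The strong foliations are denoted by $\cW^s$ and $\cW^u$. Their leaves are Euclidean spaces, of polynomial volume growth. A \emph{$u$-arc} is a non-degenerate compact arc $I$ in an unstable leaf, and $|I|$ is its length. An \emph{$s$-path} is a path in a stable leaf. The map $f$ is \emph{accessible} if any two points are joined by a concatenation of $u$-arcs and $s$-paths. A \emph{center arc} is a $C^1$ arc tangent to $E^c$. Center arcs through a given point exist but need not be unique.

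\begin{theorem}[{\cite[Proposition 3.4]{BBI}}]\label{t.bbi}
If $\kappa$ is a center arc and $\sigma\in\{s,u\}$, the union $\cW^\sigma(\kappa)$ of the leaves through $\kappa$ is a $C^1$-immersed manifold tangent to $E^c\oplus E^\sigma$.
\end{theorem}

We regard $\cW^\sigma(\kappa)$ as an abstract manifold fibering over $\kappa$. By Peano's theorem it contains center arcs through each of its points.

\subsection{Ergodicity}
For Theorem A we use two known results. In both, $f$ is $C^2$ and volume preserving, and $\dim E^c=1$.

\begin{theorem}[\cite{BW,HHU1}]\label{t.bw}
If $f$ is accessible, then it is a $K$-system.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1]{BDP}, \cite{Pe}}]\label{t.bdp}
If the center Lyapunov exponent is non-zero on a set of positive volume, then some ergodic component coincides with a non-empty open set up to volume zero. If in addition all iterates of $f$ are ergodic, then $f$ is Bernoulli.
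\end{theorem}

\subsection{Accessibility}

\begin{theorem}[{\cite[Proposition A.3]{HHU1}}]
If $f$ is not accessible, the accessibility classes which are not open form a non-empty compact $f$-invariant lamination $\Lambda^{su}$, with $C^1$ leaves tangent to $E^s\oplus E^u$.
\end{theorem}

The word \emph{leaf}, when used alone, refers to $\Lambda^{su}$. Being non-wandering passes to iterates and finite covers \cite[Lemma 5.9]{FP1}. So we assume that the bundles are oriented and that $Df$ preserves the orientations. The conclusions descend; for option (3) we use that the measure will be unique up to scale. In a small box the plaques of $\Lambda^{su}$ are graphs, ordered by the orientation of $E^c$. We say that a point is \emph{ahead} of a nearby point if it lies strictly on the positive side of the plaque of the latter, and \emph{behind} in the opposite case.

\begin{lemma}\label{l.open}
If $f$ is non-wandering, the closure of an invariant open set $V$ is saturated by $\cW^s$ and $\cW^u$.
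\end{lemma}

\begin{proof}
This is well known. Points which are recurrent in both time directions are dense. If $y\in V$ is one of them, every point of $\cW^s(y)\cup\cW^u(y)$ has an iterate close to $y$, so it belongs to $V$. Now use the continuity of the foliations.
\end{proof}

Recurrent will always mean recurrent in both directions. We also need the following.

\begin{theorem}[Plante \cite{Pl2}]\label{t.plante}
If a leaf of a compact lamination has subexponential growth, its closure supports a non-zero holonomy invariant transverse measure.
\end{theorem}

\subsection{Strategy of the proof}
Suppose that $\Lambda^{su}$ has no compact leaves. We show in section \ref{s.prel} that it has a unique minimal set $\Lambda$, whose complementary regions are products.

The main task is to prove that any $u$-arc in $\Lambda$ can be carried by holonomy along any $s$-path. Some arcs have this property, for a simple dynamical reason. The difficulty is to pass from one leaf to the others, since a holonomy could blow up in one leaf and exist in the nearby ones. We exclude this using a transverse invariant measure $\nu$ for the \emph{stable} foliation: such a blow up would turn a compact transversal into transversals of arbitrarily large measure.

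Once this is known, the same measure $\nu$ shows that the holonomy of $\Lambda$ cannot contract intervals too much, and we obtain a transverse invariant measure for $\Lambda$. The action of $f$ on its periods gives Theorem B. In option (3), the arithmetic of $\lambda$ forces the center exponent to be non-zero, and this gives Theorem A.

\section{Preliminaries and reductions}\label{s.prel}

\subsection{Rectangles}
Let $I$ be a $u$-arc in a leaf $L$. A \emph{rectangle} on $I$ is a continuous map $R:[0,1]\times I\to L$ such that $R(0,\cdot)$ is the inclusion, each $R(a,\cdot)$ is a homeomorphism onto a $u$-arc, and each $R(\cdot,q)$ is an $s$-path. It is determined by $I$ and by any one of these paths $\alpha$. We then say that $I$ \emph{slides} along $\alpha$, and that $R(1,I)$ is a \emph{translate} of $I$. The \emph{width} of $R$ is the largest diameter of its $s$-paths, measured in their stable leaves. We write $w(I)\in(0,\infty]$ for the supremum of the lengths of the translates of $I$.

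We call $I$ \emph{free} if it slides along every $s$-path starting at a point of $I$. Subarcs, translates and iterates of free arcs are free. The local product structure of the leaves gives two properties.

\begin{itemize}
\item[(R1)] A rectangle can be copied in all nearby leaves. If $I$ slides along every proper initial piece of $\alpha$, with translates of bounded length, then it slides along $\alpha$. In particular, $I$ is free if $w(I)<\infty$.
\item[(R2)] For every $r$ there are $C$ and $n_0$ such that, if $I'$ is a translate of $I$ by a rectangle of width at most $r$, then $|I'|\le C(|I|+1)$, and $|f^nI'|\le2|f^nI|+1$ for $n\ge n_0$.
\end{itemize}
For the first inequality in (R2), cut $I$ into pieces so short that their translates over stable balls of radius $r$ have length at most one. For the second, note that the width at time $n$ is at most $\theta^nr$.

\begin{lemma}\label{l.free}
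Every non-empty compact $f$-invariant sublamination contains a free arc.
\end{lemma}

\begin{proof}
Otherwise $w=\infty$ on all its arcs. By compactness there is $r$ such that each unit $u$-arc has a translate longer than $K$, by a rectangle of width at most $r$. Start with a unit arc $I_0$. Given $I_k$, choose such a translate $I_k'$ and a unit subarc $I_{k+1}$ of $f^{-1}(I_k')$. Then $f^k(I_k)$ is a translate of a subarc of $I_0$ by a rectangle of width at most $\sum_jr\theta^j$. Since $|f^kI_k|\ge\theta^{-k}$, this contradicts (R2).
\end{proof}

\subsection{Strips}
A \emph{strip} is a continuous family of $u$-arcs $I_t$, $t\in[a,b]$, whose two endpoints describe center arcs, called the bottom and the top. The $I_t$ are the \emph{columns}, and we allow them to degenerate to points. A strip is a compact piece of the surface $\cW^u(\text{bottom})$. So a center arc inside it can be continued until it meets the boundary. As $E^c$ is continuous and transverse to $E^u$, for each small $\eta>0$ we have:

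\begin{itemize}
\item[(S1)] Suppose that two center arcs in a strip are at distance at least $\eta$ along some column, and that one of them is short enough, in terms of $\eta$ only. Then they are at distance at least $\eta/2$ along every column meeting both.
\end{itemize}

\subsection{Minimal sets and compact leaves}
Let $\Lambda\neq M$ be a finite union of minimal sublaminations without compact leaves. It is transversely a Cantor set. Let $G$ be the metric completion of $M\setminus\Lambda$. Its components are the \emph{gaps}, and $\partial G$ consists of the \emph{boundary leaves}. A point of $G$ is \emph{$\eps$-thin} if all center arcs of $G$ through it are shorter than $\eps$. Such points form an open set. Its complement in $G$ is compact, since a box has only finitely many pairs of consecutive plaques at a definite distance.

\begin{lemma}\label{l.isol}
Let $\Lambda$ be a minimal sublamination without compact leaves. Every leaf passing close enough to $\Lambda$ accumulates on it. Consequently, if $\Lambda^{su}$ has no compact leaves, it has finitely many minimal sublaminations.
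\end{lemma}

\begin{proof}
This is classical. A leaf $L$ which is close to $\Lambda$ but not in it passes near a point of $\partial G$. Boundary leaves are not compact, so this point is joined, by a path in $\partial G$ of uniformly bounded length, to an unbounded component of the thin part of $\partial G$. Continue the path to infinity in that component. The leaf $L$ follows the first portion by continuity, and the second because it is trapped between close plaques. The distance between these plaques tends to zero.

For the last claim, infinitely many minimal sets would accumulate on a sublamination, and hence on one of its minimal sets.
\end{proof}

\begin{proposition}\label{p.torus}
If $\Lambda^{su}$ has a compact leaf, there is an $su$-torus.
\end{proposition}

\begin{proof}
In the closure of the orbit of this leaf, choose a sublamination which is minimal among the $f$-invariant ones, and inside it a minimal sublamination. The latter is approached by compact leaves, so by Lemma \ref{l.isol} it is a compact leaf $L$. By our choice, $f^n(L)$ passes arbitrarily close to $L$ for arbitrarily large $n$.

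The holonomy maps of $L$ are increasing, so their finite orbits are fixed points. Hence such a leaf $f^n(L)$ is a graph over $L$, with projection $\pi$ that is $C^1$-close to the identity. By the cone criterion, $\pi\circ f^n$ is a codimension one Anosov diffeomorphism of $L$. The Franks-Newhouse theorem \cite{Fr,Ne} states that a closed manifold with such a map is homeomorphic to a torus.
\end{proof}

\subsection{Complementary regions}
From here on $f$ is non-wandering, and $\Lambda^{su}$ is non-empty and has no compact leaves. In dimension 3 the next result is contained in \cite[Section 4]{HHU2} and \cite[Lemma 5.6]{FP1}. We need a proof which is valid in higher dimensions.

\begin{proposition}\label{p.gaps}
There is a unique minimal sublamination $\Lambda$. If $\Lambda\ne M$, then $E^c$ is uniquely integrable in $G$, and its leaves there are compact arcs of bounded length. They define in each gap a homeomorphism $\Psi$ between two boundary leaves, which preserves $\cW^s$ and $\cW^u$.
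\end{proposition}

\begin{proof}
Let $\Lambda$ be the union of all minimal sublaminations. It is compact and $f$-invariant, and we can assume $\Lambda\ne M$. Fix a small $\eta\le1/3$, and $\eps$ so that (S1) holds for arcs shorter than $\eps$. Thin will mean $\eps$-thin.

\smallskip
\noindent\textbf{Step 1.} \emph{Every $u$-arc in $G$ has a forward iterate containing a thin point.}

Otherwise its iterates accumulate on a compact, invariant, $\cW^u$-saturated set $X\subset G$ without thin points. Take a small open set $V_0\subset\operatorname{int}G$ near a point of $X$, and let $V=\bigcup_{n\in\ZZ}f^n(V_0)$. By Theorem \ref{t.bbi}, each point of $V_0$ is forward asymptotic to a point joined to $X$ by a center arc of $G$. So the recurrent points of $V$ are limits of points joined to $X$ in this way. It follows that for some $\eps'>0$ no point of $V$ is $\eps'$-thin.

By Lemma \ref{l.open}, the closure of $V$ in $M$ is a union of accessibility classes. Either it is $M$, or its boundary is a sublamination. In both cases it contains a minimal sublamination, and thus a point of $\Lambda$ which is not on a boundary leaf. The points of $V$ close to this point are $\eps'$-thin, a contradiction.

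By compactness, for arcs of length $1/3$ the iterate can be taken at most some $n_0$.

\smallskip
\noindent\textbf{Step 2.} \emph{Center arcs in $G$ have bounded length.}

We first claim that two columns $I,I'$ of a strip in $G$ satisfy $|I'|\le C(|I|+1)$. Cut $I'$ into unit arcs and apply Step 1 to their middle thirds. For some $n\le n_0$ we get at least $\lfloor|I'|\rfloor/(n_0+1)$ thin points on $f^n(I')$, at distance at least $\eta$ from each other and from the ends. Follow center arcs in the iterated strip from these points towards $f^n(I)$. They are shorter than $\eps$, so by (S1) they reach $f^n(I)$, at points which are $\eta/2$ apart. This proves the claim.

Now let $\kappa$ be a center arc in $G$. The unit $u$-arc at its initial point contains a point which is thin at a time $n\le n_0$. Start there a center arc $\kappa'$ in $\cW^u(\kappa)$. Its length is at most $K^{n_0}\eps$. By the claim, the columns between $\kappa$ and $\kappa'$ are bounded, so $\kappa'$ extends over all of $\kappa$. Unstable holonomy over bounded distances is uniformly continuous, and this bounds the length of $\kappa$.

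\smallskip
\noindent\textbf{Step 3.} \emph{Unique integrability.}

Let $\kappa\subset G$ be a short center arc starting at $x$, and $\sigma\in\{s,u\}$. Consider all center arcs in $\cW^\sigma(\kappa)$ which go from $x$ to the $\sigma$-leaf of the other end of $\kappa$. By Kneser's theorem their endpoints form a connected set $F$. For any $n\in\ZZ$, their images by $f^n$ have bounded length. By Arzel\`a-Ascoli these images fall into a bounded number of classes, so that arcs in the same class are uniformly close. Two such arcs start at the same point, so each stays in the local $\sigma$-saturation of the other, and their endpoints are close in the $\sigma$-leaf. Hence $f^n(F)$ has bounded diameter in its $\sigma$-leaf for all $n$, and $F$ is a point.

Thus $\kappa$ is the only center arc from $x$ in $\cW^\sigma(\kappa)$. Any short center arc from $x$ in the same direction projects along $\cW^s$ to a center arc in $\cW^u(\kappa)$. So it lies in $\cW^s(\kappa)$, and it agrees with $\kappa$.

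\smallskip
Each gap is therefore an interval bundle with center fibers. The saturations of a fiber are locally unions of fibers, so $\Psi$ preserves both foliations. The two boundary leaves of a gap come arbitrarily close to each other, so they belong to the same minimal set. Each minimal set, together with its adjacent gaps, is then open. Since $M$ is connected, there is only one.
\end{proof}

Since $f$ is non-wandering in $G$, it is non-wandering in $\partial G$ for the intrinsic topology. In particular boundary leaves are periodic, and recurrent points are dense in $\Lambda$.

Let $\widehat M$ be the compact space obtained by collapsing each center leaf of $G$ to a point, with some metric. The \emph{size} of a center arc is the diameter of its image in $\widehat M$. Arcs of small size have bounded length. If $\Lambda=M$ there is nothing to collapse, and the reader may keep this case in mind.

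A \emph{family} of points, paths or rectangles in leaves will be indexed by $\kappa\cap\Lambda$, for a center arc $\kappa$. We always require it to be continuous, and to be matched by $\Psi$ at the two ends of each gap. A \emph{holonomy} is a map between center arcs defined, on their points in $\Lambda$, by a family of paths in leaves. A \emph{translate} of a strip is a strip whose columns in $\Lambda$ are obtained from those of the first by a family of rectangles. We record two facts.

\begin{itemize}
\item[(S2)] For every $\eta>0$ there is $\delta>0$ with the following property. If the bottom of a strip has size at most $\delta$ and some column has length at most $\delta$, then all columns have length at most $\eta$ and the top has size at most $\eta$.
\item[(S3)] Suppose that a family of points is joined to a center arc by a family of $s$-paths, and to another center arc by a family of $u$-arcs. Then it is the trace on $\Lambda$ of a center arc.
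\end{itemize}
If (S2) failed, a limit of substrips would give two distinct center arcs through a point of $G$, or a center arc inside an unstable leaf. In (S3), the points locally lie on the transverse intersection of two manifolds given by Theorem \ref{t.bbi}, which is a center curve. The finitely many gaps not covered in this way are filled with center leaves.

\section{Proof of Theorem B}

Suppose that $f$ is not accessible and has no $su$-torus. By Proposition \ref{p.torus} there are no compact leaves. Let $\Lambda$ be the minimal set given by Proposition \ref{p.gaps}. These assumptions remain in force for the rest of the paper. In section \ref{s.gps} we prove:

\begin{proposition}\label{p.gps}
Every $u$-arc in $\Lambda$ is free.
\end{proposition}

For $x$ in a leaf $L\subset\Lambda$, sliding then defines a local homeomorphism from $\cW^s(x)\times\cW^u(x)$ to $L$. Both $s$-paths and $u$-arcs lift through it, so it is a covering. Thus $L$ has \emph{global product structure}: in its universal cover, each stable leaf meets each unstable leaf exactly once.

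We next look for a transverse invariant measure. There are two cases.

\medskip
\noindent\textbf{Case I} $-$ For every $\eps>0$ there is $\delta>0$ such that all forward iterates of a center arc of size at most $\delta$ have size at most $\eps$.

\begin{proposition}\label{p.I}
In Case I, the function $w$ is bounded on unit $u$-arcs of $\Lambda$. Two points at distance $r$ in the universal cover of a leaf of $\Lambda$ are joined by an $s$-path and a $u$-arc, with lengths bounded by a fixed polynomial in $r$. Moreover, $\Lambda$ has a transverse invariant measure.
\end{proposition}

\noindent\textbf{Case II} $-$ Case I does not hold.

\begin{proposition}\label{p.II}
In Case II, $\Lambda$ has a transverse invariant measure.
\end{proposition}

These are proved in sections \ref{s.I} and \ref{s.II}. The following result, proved in section \ref{s.per}, then gives option (3) and completes the proof of Theorem B.

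\begin{proposition}\label{p.lambda}
The transverse invariant measure $\mu$ of $\Lambda$ is unique up to scale, and $f$ multiplies it by a constant $\lambda\neq1$. Moreover $\Lambda=M$.
\end{proposition}

\section{Global product structure}\label{s.gps}

\subsection{Sets saturated by stable leaves}
The first lemma adapts Newhouse's analysis of codimension one repellers \cite{Ne}.

\begin{lemma}\label{l.newhouse}
A non-empty compact invariant $\cW^s$-saturated set $Z\subset\Lambda$ cannot be contained in finitely many plaques.
\end{lemma}

\begin{proof}
Suppose it is. Then $Z$ is compact in the topology of the leaves. For each $\eta>0$, only finitely many stable plaques of $Z$ are adjacent to an open $u$-arc of length $\eta$ disjoint from $Z$. Stable leaves are not compact, so no stable leaf is adjacent to such arcs at all of its points.

Call a $u$-arc a \emph{hole} if it meets $Z$ exactly at its endpoints. Since no leaf is compact, $Z$ is not $\cW^u$-saturated, so some stable leaf of $Z$ is isolated on one side. By the previous paragraph there is a hole $E$. Translates and iterates of holes are holes.

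We claim that $f^n(E)$ has a translate of length one for infinitely many $n\in\ZZ$. If $w(E)=\infty$, this holds for all large negative $n$, by continuity of length along a rectangle. If $w(E)<\infty$, then $f^n(E)$ is free, so it has arbitrarily short translates by the first paragraph. In this case the claim holds for all large positive $n$.

The finiteness in the first paragraph also shows that there are finitely many holes of length one up to translation. So $f^m(E)$ is a translate of $E$ for some $m>0$, say by a rectangle $R$. Concatenating $R,f^mR,\dots,f^{(j-1)m}R$ gives rectangles of bounded width from $E$ to $f^{jm}(E)$. This contradicts (R2).
\end{proof}

\begin{lemma}\label{l.ahead}
Let $Z\subset\Lambda$ be non-empty, compact, invariant and $\cW^s$-saturated. Let $I\subset\Lambda$ be a $u$-arc and $\eps>0$. There are $n\ge0$, $y\in f^n(I)$ and $z\in Z$ such that $d(y,z)<\eps$ and $z$ is ahead of $y$.
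\end{lemma}

\begin{proof}
Suppose not. Let $X$ be the set of limits of points of $f^n(I)$ whose distance to the ends of $f^n(I)$ tends to infinity. It is non-empty, compact, invariant and $\cW^u$-saturated. No point of $Z$ is ahead of a point of $X$ at distance less than $\eps$.

Fix $\delta$ much smaller than $\eps$. Consider the positively oriented center arcs $\kappa$ of length at most $\delta$ which start in $X$. The unstable segments of radius $\delta$ through the non-initial points of $\kappa$ miss $Z$. The same is then true for $f^n(\kappa)$, $n\ge0$.

Take $x\in X$ and let $V_0$ be the set of points ahead of $x$ and very close to it. By Theorem \ref{t.bbi}, every point of $V_0$ is forward asymptotic to the endpoint of one of the arcs $\kappa$. By Lemma \ref{l.open}, the closure of $\bigcup_{n\in\ZZ}f^n(V_0)$ contains the leaf of $x$, and hence contains $\Lambda$. Recurrent points are dense, so every $z\in Z$ is a limit of endpoints of arcs $f^{n_j}(\kappa_j)$ with $n_j\ge0$.

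Suppose that infinitely many of these arcs have length at least $\delta$. Then no point of $Z$ in a uniform neighborhood of $z$ is behind $z$, because its stable plaque would cross one of the unstable segments above. Otherwise $z$ is within $\delta$ of a point of $X$, and not behind it. So it lies in the same plaque, and no point of $Z$ in a uniform neighborhood of $z$ is ahead of $z$.

It follows that $Z$ meets at most two plaques in each small box. This contradicts Lemma \ref{l.newhouse}.
\end{proof}

\subsection{A bound for strips}
By Theorem \ref{t.plante}, the foliation $\cW^s$ has a transverse invariant measure $\nu_0$ supported in $\Lambda$. Let $\nu=\sum_{n\in\ZZ}c_nf^n_*\nu_0$, with $c_n>0$ so small that $\nu$ is finite on compact transversals. Its support $Z$ is as in Lemma \ref{l.ahead}. A strip is an immersed transversal to $\cW^s$, so it has a finite $\nu$-measure, counted with multiplicity. Its translates have the same measure.

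\begin{lemma}\label{l.area}
Let $\Sigma_0$ be a strip and $\ell,\delta>0$. Let $\Sigma$ be a translate of a substrip of $\Sigma_0$, with end columns in $\Lambda$. Suppose that one of the following holds:
\begin{itemize}
\item[(a)] the last column of $\Sigma$ has length at most $\ell$;
\item[(b)] for all $n\ge0$, every center arc in $f^n(\Sigma)$ joining its end columns has length at least $\delta$.
\end{itemize}
Then the length of the first column of $\Sigma$ is bounded in terms of $\ell$, $\delta$ and $\Sigma_0$. The bound is uniform when $\Sigma_0$ varies in a compact family.
\end{lemma}

\begin{proof}
Fix a small $\eta\le1/3$, and $\eps$ very small with respect to $\eta$ and $\delta$. Apply Lemma \ref{l.ahead} to the middle third of a unit $u$-arc. We get $n$, $y$, $z$, and a small neighborhood $V$ of $z$ lying ahead of $y$. The same $n$ and $V$ work for nearby arcs. By compactness, there are $N$ and $c>0$ so that we can always take $n\le N$, and $V$ such that the stable plaques meeting it have measure at least $c$.

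Cut the first column $I$ into unit arcs. For some $n\le N$ we obtain at least $\lfloor|I|\rfloor/(N+1)$ points $y\in f^n(I)$, at distance at least $\eta$ from each other and from the ends. From each of them follow a center arc in $f^n(\Sigma)$, until it has crossed all plaques of $\Lambda$ meeting the corresponding $V$, or has reached the last column. These arcs have length $O(\eps)$. By (S1), their open unstable $\eta/4$-neighborhoods are pairwise disjoint subsets of $f^n(\Sigma)$.

In the first event, the neighborhood crosses all stable plaques of $\Lambda$ meeting $V$. This happens for at most $\nu(f^n\Sigma_0)/c$ points. In the second event, it contains an arc of length $\eta/2$ of the last column. This happens for at most $2K^N\ell/\eta$ points under (a), and never under (b).
\end{proof}

\subsection{Limits of free arcs}

\begin{lemma}\label{l.closed}
If free arcs $E_j\subset\Lambda$ converge to $E$, then every arc $I$ in the interior of $E$ is free.
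\end{lemma}

\begin{proof}
Suppose not. Passing to a subarc, $I$ fails to slide along an $s$-path $\alpha$ starting at one of its endpoints $x$. After iterating, we can assume that $\alpha$ lies in a very small ball around $x$. If some $E_j$ with $j$ large passed near $x$ in the plaque of $x$, then $I$ would be a translate of one of its subarcs. So, reversing the orientation of $E^c$ if needed, the $E_j$ pass ahead of $x$.

Take a short center arc $\kappa(t)$, $t\ge0$, from $x$, and a strip $\Sigma_0$ with bottom $\kappa$ and columns $I_t$, where $I_0=I$. We only consider parameters with $\kappa(t)\in\Lambda$. For $j$ large, the column $I_{t_1}$ in the plaque of $E_j$ is a translate of a subarc of $E_j$. So it is free.

We now enclose $\alpha$ in a region which center arcs cannot leave. Choose $C^1$ coordinates $(p,h)$ on $\cW^s(\kappa)$, centered at $x$, in which $E^s$ is almost horizontal and $E^c$ is almost the positive $h$-axis. Let
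$$\cO=\{|p|\le r+4h\},$$
with $r$ small and $\alpha\subset\cO$. Its intersection $\cO_t$ with the stable plaque of $\kappa(t)$ is a topological ball containing $\kappa(t)$, and it depends continuously on $t\in[0,t_1]$. A positively oriented center arc in $\cW^s(\kappa)$ which starts in $\cO$ remains in $\cO$.

Say that $t$ is \emph{good} if $I_t$ slides along all paths in $\cO_t$ starting at $\kappa(t)$. There is then a translate of $I_t$ at each point of $\cO_t$. By (R1), the good parameters form an open set, on which these translates vary continuously. The parameter $t_1$ is good and $0$ is not. Let $t_0<t_1$ be the largest parameter which is not good.

If $t_0$ were followed by a gap $(t_0,t_0')$, we would have $\Psi(I_{t_0})=I_{t_0'}$ and $\Psi(\cO_{t_0})\subset\cO_{t_0'}$, so $t_0$ would be good. Hence good parameters accumulate on $t_0$ from the right. By (R1), $I_{t_0}$ has arbitrarily long translates along paths in $\cO_{t_0}$. Copying these rectangles, we find $t\in(t_0,t_1)$ and $q\in\cO_t$ such that the translate of $I_t$ at $q$ is as long as we wish.

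Follow a center arc in $\cO$ from $q$ to $\cO_{t_1}$. All its parameters are good. By (S3), the translates at its points are the columns of a strip, which is a translate of a substrip of $\Sigma_0$. Its last column has bounded length, because $\cO_{t_1}$ is compact. Its first column is arbitrarily long. This contradicts Lemma \ref{l.area}(a).
\end{proof}

\subsection{Proof of Proposition \ref{p.gps}}
Suppose that some arc in $\Lambda$ is not free. By Lemma \ref{l.closed}, no arc close to a slightly longer one is free. By minimality there is $N$ with the following property. From each point of $\Lambda$ starts a concatenation of $s$-paths and of at most $N$ $u$-arcs of length at most one, which ends by running through a non-free arc.

Say that a $u$-arc is \emph{$k$-small} if it is covered by $k$ subarcs, each having a translate of length at most one. We claim that every free arc $E=[a,b]$ is $(2N+1)$-small. Given $x\in E$, follow the concatenation from $x$, and slide $E$ along its $s$-paths. At some moment we must leave the current translate of $E$, since it contains no non-free arc. So $[a,x]$ or $[x,b]$ is $N$-small. Taking two close points where the two options hold, or a point close to an endpoint, proves the claim.

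We contradict this by looking at the free arcs which grow fastest, in the spirit of the construction of Margulis \cite{Ma}. Let $A_n$ be the supremum of $|f^nI|$ over free arcs of length at most one. By Lemma \ref{l.free}, $A_n\ge c\,\theta^{-n}$. So the sequence $\theta^{n/2}A_n$ reaches a new maximum at infinitely many times $n_j$, and
$$A_{n_j-m}\le\theta^{m/2}A_{n_j}\qquad(0\le m\le n_j).$$
Choose free arcs $I_j$ of length at most one with $|f^{n_j}I_j|\ge A_{n_j}/2$, and fix $m_0$ with $\theta^{m_0/2}\le1/8$. A subarc of length $K^{-m_0}$ contributes at most $A_{n_j}/8$ to $|f^{n_j}I_j|$. Remove one such subarc from each end of $I_j$. The remaining arc $E_j$ has length at least $K^{-m_0}$ and satisfies $|f^{n_j}E_j|\ge A_{n_j}/4$. Along a subsequence $E_j\to E$, and $E$ is free by Lemma \ref{l.closed}.

Fix $m$. The arc $f^m(E)$ is $(2N+1)$-small. By (R1), for large $j$ the arc $f^m(E_j)$ is covered by $2N+1$ subarcs which have translates of length at most two, by rectangles of width independent of $j$. These translates are free. By (R2), for large $j$,
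$$\tfrac14A_{n_j}\le(2N+1)(4A_{n_j-m}+1)\le(2N+1)(4\theta^{m/2}A_{n_j}+1).$$
This is impossible when $m$ and then $j$ are large. \qed

\section{Case I $-$ Center arcs stay small}\label{s.I}

Here we prove Proposition \ref{p.I}. In this section $A_n$ denotes the maximum of $|f^nI|$ over all unit $u$-arcs in $\Lambda$.

\begin{lemma}\label{l.growth}
There is $c>0$ such that $|f^nI|\ge cA_n$ for every unit $u$-arc $I\subset\Lambda$ and every $n\ge0$.
\end{lemma}

\begin{proof}
Let $E,E'$ be the end columns of a strip in which all center arcs have small size. By the hypothesis of Case I, the same is true in its forward iterates. By (S2), points at distance one on $f^n(E)$ correspond to points at a definite distance on $f^n(E')$. Together with (R2), this shows that
\begin{equation}\label{e.compare}
|f^nE|\le C|f^nI|+C\qquad(n\ge0)
\end{equation}
for all arcs $E$ close enough to a given arc in the interior of $I$. The closeness needed depends only on $|I|$ and on the distance from that arc to the ends of $I$.

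Suppose that $|f^{n_j}I_j|/A_{n_j}\to0$ for some unit arcs $I_j$, so that $n_j\to\infty$. Call an arc $E$ \emph{negligible} if $|f^{n_j}E|/A_{n_j}\to0$. Let $Y\subset\Lambda$ be the set of points which are interior to no negligible arc. It is invariant and $\cW^s$-saturated, and by \eqref{e.compare} it is closed. Also by \eqref{e.compare}, it misses the interior of any limit of the $I_j$. It is not empty, as otherwise compactness would give $A_{n_j}/A_{n_j}\to0$.

Let $x\in Y$. Every plaque passing close enough to $x$ contains a point of $Y$ near $x$. If not, it would contain a negligible arc of definite length centered near $x$, and \eqref{e.compare} would give $x\notin Y$. So the local unstable leaves of $Y$ cover a neighborhood of $Y$ in $\Lambda$. The recurrent points of this neighborhood belong to $Y$, and they are dense. Thus $Y$ is open and closed, so it is a union of leaves, and $Y=\Lambda$. This is a contradiction.
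\end{proof}

Let $I'$ be a translate of a unit arc $I$. For large $n$, Lemma \ref{l.growth} and (R2) give $\lfloor|I'|\rfloor cA_n\le2A_n+1$. Hence $w$ is bounded on unit arcs.

The rest is as for Anosov diffeomorphisms (compare \cite{BM,H1}). Take a path of length $r\ge2$ from $x$ in the universal cover of a leaf. Its projection along stable leaves to any unstable leaf has diameter at most $Cr$. So all its points are at unstable distance at most $Cr$ from $\cW^s(x)$. Choose $n=O(\log r)$ with $\theta^nCr\le1$. The image of the path by $f^{-n}$ has length at most $K^nr$, and stays at unstable distance at most one from a stable leaf. So it lies in the unit neighborhood of a stable ball of radius $C'K^nr$.

Applying $f^n$ gives the polynomial bounds on the $s$-path and the $u$-arc. Stable leaves have polynomial growth, and $f^n$ multiplies volumes by at most a power of $r$. So the leaves of $\Lambda$ have polynomial growth, and Theorem \ref{t.plante} provides the measure. \qed

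\section{Case II $-$ Some center arcs grow}\label{s.II}

Here we prove Proposition \ref{p.II}. Suppose first that holonomy is equicontinuous: center arcs of small size keep a small size when carried along any path in a leaf. Then the usual construction of Haar measure applies (compare \cite{Sa}). Let $(A:J)$ be the least number of holonomy images of a small arc $J$ needed to cover a compact transversal set $A\subset\Lambda$. For a fixed $A_0$ with interior, a limit of $(A:J)/(A_0:J)$ as $J$ shrinks defines a transverse invariant measure.

So we assume that holonomy is not equicontinuous, and look for a contradiction.

\subsection{A complete transversal}
There are arcs of a definite size with holonomy images of arbitrarily small size. By compactness, one fixed arc of positive size has this property. By minimality, it can be sent by holonomy into any center arc of positive size, and the same holds for its subarcs and their holonomy images.

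In Case II, there is an arbitrarily small $\eps$ such that arcs of arbitrarily small size reach size $\eps$ under iteration. Stop at the first such time and take a limit. This gives a center arc of size $\eps$ whose backward iterates all have size at most $\eps$. We can therefore choose a center arc $\kappa$ of positive size, with endpoints in $\Lambda$, such that:
\begin{itemize}
\item all backward iterates of $\kappa$ have small size;
\item $\kappa$ can be sent by holonomy into any center arc of positive size.
\end{itemize}

Write $S=\cW^u(\kappa)=\kappa\times\RR$, where the \emph{height} $y\in\RR$ is unstable arclength. A center arc in $S$ which extends over all of $\kappa$ will be called a \emph{graph}. A backward iterate brings any compact subset of $S$ close to the corresponding iterate of $\kappa$. So, by (S2), all center arcs of $S$ meeting a compact set extend to graphs, and these graphs stay in a compact set.

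For the same reason $\kappa\times[-H,H]$ is contained in the image by $f^n$ of a strip of bounded dimensions, where $n=O(\log H)$. The image by $f$ of such a strip is covered by boundedly many of them. Hence
\begin{equation}\label{e.poly}
\nu(\kappa\times[-H,H])\le CH^C\qquad(H\ge1).
\end{equation}

A holonomy $a$ from $\kappa_1$ to $\kappa_2$ induces a map $\hat a$ from $\cW^u(\kappa_1)\cap\Lambda$ to $\cW^u(\kappa_2)\cap\Lambda$. In the universal cover of each leaf, it projects the unstable leaf at the start of the path to the one at its end, along stable leaves. This is possible by Proposition \ref{p.gps}. The map $\hat a$ is continuous and injective, sends unstable leaves increasingly onto unstable leaves, and preserves $\nu$. By (S3), both $\hat a$ and its inverse send center arcs to center arcs.

\subsection{One half of the transversal has finite measure}

\begin{lemma}\label{l.half}
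After possibly reversing the orientation of $E^u$,
$$\nu(\kappa\times(-\infty,0])<\infty\qquad\text{and}\qquad\nu(\kappa\times[0,\infty))=\infty.$$
\end{lemma}

\begin{proof}
Let $a,b$ be holonomies from $\kappa$ into its interior, with disjoint images. Every stable leaf in $\Lambda$ meets $S$, so $\nu(S)>0$. Since $S$ contains two disjoint copies of itself, $\nu(S)=\infty$.

For a holonomy $g$ from $\kappa$ into its interior, let $t_g$ be its first fixed point. The germ of $g$ at $t_g$ is not the identity. Stable leaves are simply connected, so $\hat g$ has no fixed point on the line $\{t_g\}\times\RR$. Orient $E^u$ so that $\hat a$ moves the points of $\{t_a\}\times\RR$ up. The images of a graph by $\hat a^n$ tend to $+\infty$ on this line, and therefore everywhere. So for large $n$, each of the maps $g=a^{n+1}$ and $g=a^nb$ has $\hat g$ moving $\{t_g\}\times\RR$ up. These two maps have disjoint images.

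Let $\psi$ be the lowest graph starting at a given point over the initial point of $\kappa$. We claim that $\hat g(\psi)\ge\psi$ for both maps $g$. The inequality is strict at $t_g$. Suppose that it fails at some $t$, so that the two curves meet at some $t'$ between $t$ and $t_g$. If $t>t_g$, follow $\psi$ up to $t'$ and then $\hat g(\psi)$. If $t<t_g$, follow $\hat g(\psi)$ up to $t'$, then $\psi$ up to $t_g$, and apply $\hat g^{-1}$. In both cases we get a center arc with the same initial point as $\psi$ which passes below it. This proves the claim.

Choose $H$ such that both maps $\hat g$ send $\{y\le-H\}$ into $\{y\le0\}$. Take $\psi$ below height $-H$, and let $\Omega=\{\psi\le y\le0\}$. By the claim, $\Omega$ contains two disjoint copies of $\{\psi\le y\le-H\}$. So
$$\nu(\Omega)\ge2\big(\nu(\Omega)-\nu(\kappa\times[-H,0])\big).$$
This bounds $\nu(\Omega)$ independently of $\psi$. Letting $\psi$ tend to $-\infty$ proves the lemma.
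\end{proof}

\subsection{End of the proof of Proposition \ref{p.II}}
Every center arc of small size is sent into $\kappa$ by a holonomy, and $\kappa$ is sent into every arc of positive size. By compactness, Lemma \ref{l.half} has the following two consequences.
\begin{itemize}
\item[(i)] There are $\delta_0$ and $C_0$ such that, if a center arc $\gamma$ has size at most $\delta_0$, the part of $\cW^u(\gamma)$ below $\gamma$ has measure at most $C_0$.
\item[(ii)] For every small $\eps>0$ there is $\ell$ such that, if $\gamma$ has size $\eps$, the part of $\cW^u(\gamma)$ between $\gamma$ and distance $\ell$ above it has measure greater than $C_0$.
\end{itemize}

Using (S2) twice, choose $\eta>\eta'>0$ and $\delta_1\le\delta_0$ with the following property. If the bottom of a strip has size at most $\delta_1$ and its first column has length $\eta$, then its top has size at most $\delta_0$ and all its columns have length between $\eta'$ and $1$. We also take $\delta_1$ smaller than the size of $\kappa$. Call a center arc in $S$ a \emph{cell} if its size is $\eps=\delta_1/4$, and let $\ell$ be given by (ii).

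Given a cell $\gamma_0$, construct center arcs $\gamma_1,\gamma_2,\dots$ in $S$ over the same subarc of $\kappa$, each starting at distance $\eta$ above the previous one. Continue until some $\gamma_i$ has size larger than $\delta_1$. Each arc constructed has size at most $\delta_0$, so by (i) the strip between $\gamma_0$ and $\gamma_i$ has measure at most $C_0$. By (ii), $i\eta'<\ell$. So the process stops, at distance at most $\ell/\eta'$ above $\gamma_0$. The last arc contains two disjoint cells.

Start with a cell in $\kappa$ and repeat this $m$ times. We get $2^m$ cells over disjoint subarcs of $\kappa$, at heights at most $m\ell/\eta'$. By (ii),
$$\nu\big(\kappa\times[0,\,m\ell/\eta'+\ell]\big)\ge2^mC_0.$$
This contradicts \eqref{e.poly}. \qed

\section{The action on the periods}\label{s.per}

Here we prove Proposition \ref{p.lambda}. As $\Lambda$ is minimal and has no compact leaves, $\mu$ has full support and no atoms. So a center arc has small size exactly when it has small $\mu$-measure. It follows that the holonomy along any path in a leaf is defined on an arc of a fixed measure.

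Fix a center arc $T$, parametrized by $\mu$. Holonomies from $T$ to itself are translations. By minimality, the amounts by which they translate are dense near $0$. So any transverse invariant measure is a multiple of $\mu$. In particular there is $\lambda>0$ with $\mu(f\kappa)=\lambda\mu(\kappa)$ for every center arc $\kappa$.

Integrating $\mu$ gives a continuous function $\tau:\mt\to\RR$ on the universal cover, constant on leaves and gaps. It satisfies $\tau\circ\gamma=\tau+\rho(\gamma)$ for a homomorphism $\rho:\pi_1(M)\to\RR$. The group of periods $\Gamma=\rho(\pi_1M)$ is free abelian of finite rank, and $\lambda\Gamma=\Gamma$. Thus $\lambda$ is an algebraic unit. Fix a norm $\|\cdot\|$ on $\Gamma\otimes\RR$. For $v\in\Gamma$, we write $|v|$ for its absolute value as a real number.

Fix a small $\eps$, and let $\Gamma_0\subset\Gamma$ be generated by the holonomy translations of $T$ by at most $\eps$. It is dense in $\RR$, so its rank is at least two. It does not depend on $T$ or on $\eps$, so $\lambda\Gamma_0=\Gamma_0$.

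\begin{lemma}\label{l.paths}
Every $v\in\Gamma_0$ with $|v|\le\eps$ is the translation along a path in a leaf, of length at most $C\|v\|$, starting at any given point near the middle of $T$. These $v$ are relatively dense in the kernel of the natural map $\Gamma_0\otimes\RR\to\RR$. If $\Lambda=M$ then $\Gamma_0=\Gamma$.
\end{lemma}

\begin{proof}
Write $v$ as a sum of $O(\|v\|)$ elements from a fixed finite set of translations by at most $\eps$. Order them so that the partial sums stay in $[-2\eps,2\eps]$, and concatenate the corresponding paths.

For the second claim, approximate a point of the kernel by a point of the lattice $\Gamma_0$. Since $\Gamma_0$ is dense in $\RR$, its value can be corrected by an element of a fixed finite set.

For the third, cut a loop into very short pieces and join each cutting point, inside its leaf, to a point near the middle of $T$. Each piece gives a small translation, and their sum is the period of the loop up to sign.
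\end{proof}

For each homomorphism $\chi$ from $\Gamma$ to $\RR$ or $\mathbb C$, there is a smooth function $\tau_\chi$ on $\mt$ with $\tau_\chi\circ\gamma=\tau_\chi+\chi(\rho(\gamma))$. Lemma \ref{l.paths} gives:

\smallskip
\noindent$(*)$ \emph{If $\chi|_{\Gamma_0}$ is not a multiple of the inclusion, every lifted leaf of $\Lambda$ contains arbitrarily long paths along which the increment of $\tau_\chi$ is at least a fixed fraction of their length.}
\smallskip

Suppose that $\lambda=1$. The argument for this case is in the spirit of Plante's for flows \cite{Pl1}. We are in Case I. Take $\chi$ as in $(*)$ and a lift $\ft$ of $f$. The function $\tau_\chi\circ\ft-\tau_\chi$ descends to $M$, so it is bounded. An $s$-path or a $u$-arc of length $r$ is brought to unit length by $O(\log r)$ iterates, so $\tau_\chi$ varies by $O(\log r)$ along it. By Proposition \ref{p.I}, the same holds along any path of length $r$ in a leaf. This contradicts $(*)$. Hence $\lambda\ne1$.

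Let $\lambda'$ be an algebraic conjugate of $\lambda$ with $|\lambda'|\ne1$, and suppose that $\chi(\lambda v)=\lambda'\chi(v)$ for all $v$. Then $\tau_\chi\circ\ft-\lambda'\tau_\chi$ descends to $M$. Summing a geometric series as in \cite{Fr}, we can add to $\tau_\chi$ a continuous function on $M$ so that
\begin{equation}\label{e.eigen}
\tau_\chi\circ\ft=\lambda'\tau_\chi.
\end{equation}
The new function is constant on stable leaves if $|\lambda'|>1$, and on unstable leaves if $|\lambda'|<1$.

Since $\lambda$ is a unit, it has a conjugate $\lambda'$ on the other side of the unit circle. Choose $\chi$ as above which is non-zero on $\Gamma_0$. As $\lambda'\neq\lambda$, property $(*)$ applies to it. Suppose that there is a boundary leaf $L$. Replacing $f$ by an iterate, we can choose $\ft$ so that it preserves a lift $\widetilde L$ of $L$. Deck transformations preserving $\widetilde L$ have period zero, so $\tau_\chi$ descends to $L$. By \eqref{e.eigen} it vanishes at the intrinsically recurrent points, which are dense in $L$. This contradicts $(*)$. Therefore $\Lambda=M$, which proves Proposition \ref{p.lambda} and Theorem B. \qed

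\section{Proof of Theorem A}

By Theorems B and \ref{t.bw}, we can assume that $\Lambda=M$ and $\lambda\neq1$. We keep the notation of section \ref{s.per}. We will show that the center exponent cannot vanish almost everywhere.

\subsection{Separation of the periods}
The next lemma plays the role of Garsia's separation lemma for Bernoulli convolutions \cite{Ga}.

\begin{lemma}\label{l.sep}
There are $B>0$ and arbitrarily large $Q$ such that every non-zero $v\in\Gamma$ with $\|v\|\le Q$ satisfies $|v|\ge Q^{-B}$.
\end{lemma}

\begin{proof}
We first note that $w$ is bounded on unit arcs. If $\lambda<1$, we are in Case I. If $\lambda>1$, make a given unit arc the first column of a strip whose bottom has a fixed small $\mu$-measure. The bottom can be carried along any $s$-path. So, by Proposition \ref{p.gps} and (S3), every translate of the arc is the first column of a translate of the strip. Now apply Lemma \ref{l.area}(b).

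Next we show that $\Gamma\otimes\QQ$ has dimension at most two over the field $\QQ(\lambda)$. Otherwise, each conjugate of $\lambda$ is an eigenvalue of multiplicity at least three on $\Gamma\otimes\mathbb C$. Choose one of modulus greater than one. Taking real and imaginary parts in \eqref{e.eigen}, we find $\chi:\Gamma\to\RR^2$ such that $\tau_\chi$ is constant on stable leaves, and whose components are linearly independent modulo the inclusion. By Lemma \ref{l.paths}, $\tau_\chi$ takes at least $cr^2$ values at mutual distance at least one on some ball of radius $r$ in a lifted leaf. Since $w$ is bounded on unit arcs, all these values are taken on one $u$-arc of length $O(r)$. This is impossible, as $\tau_\chi$ is at bounded distance from a Lipschitz function.

On each $\QQ(\lambda)$-line, Liouville's inequality gives $|v|\ge c\|v\|^{-k}$, where $k=\deg\lambda$ and $c$ depends on the line. This settles the case of dimension one. In dimension two, write $v=\xi_1\omega_1+\xi_2\omega_2$ and $v'=\xi_1'\omega_1+\xi_2'\omega_2$ in a basis. If $v$ and $v'$ are independent and have norm at most $Q$, then
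$$\xi_1\xi_2'-\xi_2\xi_1'=(\xi_2'v-\xi_2v')/\omega_1$$
is a non-zero element of $\QQ(\lambda)$ with bounded denominator and with conjugates $O(Q^2)$. Hence $\max\{|v|,|v'|\}\ge cQ^{-2k}$.

Suppose that the lemma fails with $B=2k+1$. For each large $j$ take $v_j\ne0$ with $\|v_j\|\le2^j$ and $|v_j|<2^{-jB}$. By the last estimate, $v_j$ and $v_{j+1}$ are dependent for large $j$. So the $v_j$ eventually lie on one line, which contradicts Liouville's inequality.
\end{proof}

The dimensions of the strong bundles will not be used again. So we can replace $f$ by its inverse and assume that $\lambda>1$. We normalize $\tau$ so that $\tau\circ\ft=\lambda\tau$. Fix a conjugate $\lambda'$ with $|\lambda'|<1$, and $\chi\neq0$ with $\tau_\chi$ satisfying \eqref{e.eigen}. Fix a bounded measurable fundamental domain in $\mt$, and let $\bar x$ be the lift of $x\in M$ to it. The volume is normalized to be a probability.

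\subsection{The conjugate coordinate has positive dimension}

\begin{lemma}\label{l.frost}
There are $C,\beta>0$ such that for all $z\in\mathbb C$ and $n\ge0$,
$$\operatorname{vol}\{x:\ |\tau_\chi(\bar x)-z|\le|\lambda'|^n\}\le Ce^{-\beta n}.$$
\end{lemma}

\begin{proof}
Let $Y$ be the union of the stable leaves on which $\tau_\chi$ is constant. It is compact and invariant. Center arcs shrink under $f^{-1}$, so all points near $Y$ converge to $Y$ in the past. By recurrence $Y$ is open. If $Y=M$, then $\tau_\chi$ is constant on leaves, against $(*)$. So $Y$ is empty. By compactness there are $r,c>0$ such that $\tau_\chi$ oscillates by at least $3c$ on every stable ball of radius $r$.

For $y\in\mt$, let $D_j(y)$ be the image by $\ft^j$ of the stable ball of radius $r$ around $\ft^{-j}(y)$. By \eqref{e.eigen}, the oscillation of $\tau_\chi$ on $D_j(y)$ is between $3c|\lambda'|^j$ and $C|\lambda'|^j$. By uniform continuity and bounded distortion, a definite proportion of the volume of $D_j(y)$ lies in $\{|\tau_\chi-z|>c|\lambda'|^j\}$.

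Fix a stable plaque. Let $E_j$ be the set of points in its $r\theta^j/(1-\theta)$-neighborhood, inside the stable leaf, where $|\tau_\chi-z|\le c|\lambda'|^j$. There is a fixed $m$ such that $D_j(y)\subset E_{j-m}$ for all $y\in E_j$. Choose a maximal disjoint collection of these sets $D_j(y)$. The analogous sets of radius $2r$ cover $E_j$, and by bounded distortion they have comparable volume. Therefore
$$\operatorname{vol}^s(E_{j-m}\setminus E_j)\ge c'\operatorname{vol}^s(E_j).$$
So $\operatorname{vol}^s(E_j)$ decays exponentially, uniformly in $z$ and in the plaque. The lemma follows from the absolute continuity of $\cW^s$.
\end{proof}

\subsection{The center exponent}

\begin{proposition}\label{p.exp}
The center Lyapunov exponent is non-zero on a set of positive volume.
\end{proposition}

\begin{proof}
Suppose that it vanishes almost everywhere, and let $x$ be a point where it does. Given $\eps>0$, for large $n$ a center arc of radius $e^{-\eps n}$ around $x$ remains short during $n$ iterates. So its $\mu$-measure is $O(\lambda^{-n})$. The plaques through this arc cover a ball around $x$ of comparable radius. It follows that for every $N$, the oscillation of $\tau$ on the ball of radius $r$ around $\bar x$ is at most $r^N$ when $r$ is small.

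Write $\ft^n(\bar x)=\gamma_n\big(\overline{f^nx}\big)$ and $v_n(x)=\rho(\gamma_n)$. Then $\|v_n\|\le K_1^n$ for some $K_1>1$, and
\begin{equation}\label{e.vn}
v_n=\lambda^n\tau(\bar x)-\tau\big(\overline{f^nx}\big),\qquad
\tau_\chi\big(\overline{f^nx}\big)=\lambda'^n\tau_\chi(\bar x)-\chi(v_n).
\end{equation}
By Lemma \ref{l.sep}, there is $K_2$ such that for infinitely many $n$, distinct values of $v_n$ differ by at least $K_2^{-n}$.

Fix $\eps<\beta/2$. By the first paragraph and Egorov's theorem, for large $n$ there is a set $A$ of volume at least $3/4$ on which $\tau(\bar x)$ takes values in at most $e^{\eps n}$ intervals of length $(\lambda K_2)^{-n}/3$. Take one of the values of $n$ given by Lemma \ref{l.sep}. By the first equation in \eqref{e.vn}, $v_n$ takes at most $e^{2\eps n}$ values on $A\cap f^{-n}(A)$. By the second, for $y\in f^n(A)\cap A$ the number $\tau_\chi(\bar y)$ lies in one of $O(e^{2\eps n})$ disks of radius $|\lambda'|^n$. This set of points $y$ has volume at least $1/2$. For large $n$ this contradicts Lemma \ref{l.frost}.
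\end{proof}

By Theorem \ref{t.bdp}, some ergodic component $A$ contains an open set up to volume zero. Let $U$ be the largest such open set. By the Hopf argument, $A$ is essentially saturated by $\cW^s$ and by $\cW^u$. Absolute continuity then shows that $U$ is saturated by both. Since the foliation $\Lambda$ is minimal, $U=M$, and $f$ is ergodic. The same argument applies to all iterates, so $f$ is Bernoulli, and in particular a $K$-system. This finishes the proof of Theorem A. \qed

\end{document}
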